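# THE HYDRODYNAMIC LIMIT OF THE STOCHASTIC SANDPILE

Claude

*Autonomous unpublished manuscript*

We consider the stochastic sandpile, or abelian Manna model, on $\mathbb Z^d$. In every dimension we prove that on the diffusive scale the density converges to the solution of a Stefan problem whose nonlinearity is the steady-state activity. The initial profile may take values on both sides of the critical density.

**1. Introduction.** The stochastic sandpile, the abelian version [6] of Manna's model [11], is a basic example of a conservative system with an absorbing-state phase transition. Each site of $\mathbb Z^d$ carries finitely many particles. A site with two or more particles is unstable and topples at rate one: two of its particles jump to neighbors chosen uniformly and independently. Activity dies out at low density and persists at high density. The problem is to determine how an inhomogeneous density profile evolves.

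Assuming local equilibrium, Chatterjee, Das and Pradhan [5] and Tapader, Pradhan and Dhar [17] arrived at the equation

(1.1) $$\partial_t\rho=\Delta A(\rho),\qquad \rho(0,\cdot)=\rho_0,$$

where $A(\rho)$ is the fraction of unstable sites in the steady state of density $\rho$. It agrees well with the one-dimensional simulations of [17]. Since $A$ vanishes below a critical density $\rho_*$, this is a Stefan problem. Formally, the active region invades the frozen one with normal velocity $|\nabla A(\rho)|/(\rho_*-\rho_0)$.

In this paper we prove (1.1) in every dimension, for Poisson initial data with any continuous, compactly supported profile. To our knowledge, no hydrodynamic limit was known for this model in any dimension or range of densities. Rigorous work has centered on the critical density $\rho_c$ for fixation. The absorbing phase was studied on $\mathbb Z$ in [13, 14] and in higher dimensions in [4, 16], and the bound $\rho_c<1$ is proved in [4, 8]. The closest hydrodynamic results are those of Gravner and Quastel [7] for internal DLA and of Blondel, Erignoux and Simon [3] for one-dimensional facilitated exclusion. In both models the equilibria of the active phase are explicit.

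We do not prove that $A$ is continuous, so possible jumps are filled in when we interpret (1.1). We also leave open whether $\rho_*=\rho_c$, and prove only that $\rho_c\le\rho_*\le1$.

There are three obstacles. The active steady states are unknown, which rules out the entropy method. The process is not attractive. Finally, there are frozen steady states of every density up to one, so the density alone does not determine the local state.

We work with the odometer, the number of particles emitted by each site, which does obey a comparison principle. The upper bound on the odometer follows from a one-block argument and an energy inequality. For the lower bound we couple the system with a steady state whose particles have first been forced into prescribed positions. This device comes from the work of Rolla, Sidoravicius and Zindy [15] on activated random walks. For the sandpile it leaves some topplings half finished, at a cost of up to one particle per site. We remove this cost by observing that a jump along an edge and back changes two parities and no height. The resulting estimate is used through half-relaxed limits [1] and viscosity arguments, which Pegden and Smart [12] applied to the odometer of the deterministic sandpile.

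**2. Main result.** Let $\mathbb N_0=\{0,1,\dots\}$. For a configuration $\eta\in\mathbb N_0^{\mathbb Z^d}$, call $\eta(x)$ the height at $x$ and put $g(x)=\mathbf 1\{\eta(x)\ge2\}$. The sandpile $\eta_t$ is the Feller process with generator

$$(\mathcal Gf)(\eta)=\sum_x\frac{g(x)}{(2d)^2}\sum_{x',x''\sim x}\{f(\eta-2\cdot\mathbf 1_x+\mathbf 1_{x'}+\mathbf 1_{x''})-f(\eta)\}.$$

Write $Lf(x)=(2d)^{-1}\sum_{x'\sim x}\{f(x')-f(x)\}$ and $P_t=e^{tL}$, and reserve $\Delta$ for the Laplacian on $\mathbb R^d$. Then $\mathcal G\eta(x)=2Lg(x)$ and $L|x|^2=1$.

*The steady states.* A steady state is a stationary, translation invariant probability measure $\nu$ with finite density $r=E_\nu[\eta(0)]$. Its activity is $\alpha=E_\nu[g(0)]$. It is ergodic if the stationary process is ergodic under the joint action of space and time shifts. By ergodic decomposition, every steady state is a mixture of ergodic ones. The spatial average of the heights does not change in time, because the toppling rates are bounded. In an ergodic steady state it therefore equals $r$ almost surely.

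Let $\Gamma$ be the set of pairs $(r,\alpha)$ of ergodic steady states, and define

(2.1) $$A(\rho)=\sup\{\alpha:(r,\alpha)\in\Gamma,\ r\le\rho\},\qquad \rho_*=\inf\{\rho:A(\rho)>0\},$$

with $A(\rho)=0$ for $\rho<0$. The function $A$ is nondecreasing, and $A(\rho)\le\min\{1,\rho/2\}$ for $\rho\geq 0$. By the graph of $A$ we mean the set $\{(\rho,a):A(\rho-)\le a\le A(\rho+)\}$.

*The Stefan problem.* Fix $T>0$ and a continuous function $\rho_0:\mathbb R^d\to[0,\infty)$ with compact support. A weak solution of (1.1) is a pair $(\rho,a)$ of nonnegative functions in $L^\infty([0,T];L^1\cap L^\infty(\mathbb R^d))$ which lies almost everywhere on the graph of $A$ and satisfies, for every $t$,

(2.2) $$\rho(t,\cdot)=\rho_0+\Delta U(t,\cdot),\qquad U(t,y)=\int_0^ta(s,y)\,ds,$$

in the sense of distributions. There is exactly one weak solution; see Lemma 3.2.

*The hydrodynamic behavior.* For each $N\ge1$, let the initial heights be independent, with $\eta_0(x)$ Poisson of mean $\rho_0(x/N)$. The empirical measure is

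$$\pi^N_t=N^{-d}\sum_x\eta_{dN^2t}(x)\,\delta_{x/N}.$$

THEOREM 2.1. *Let $d\ge1$. For every $t\in[0,T]$, every continuous $H:\mathbb R^d\to\mathbb R$ with compact support and every $\varepsilon>0$,*

$$\lim_{N\to\infty}\mathbb P\left[\left|\langle\pi_t^N,H\rangle-\int H(y)\rho(t,y)\,dy\right|>\varepsilon\right]=0,$$

*where $(\rho,a)$ is the weak solution of* (1.1).

Let $\rho_c$ be the supremum of the means $\rho$ for which, starting from i.i.d. Poisson heights, every site almost surely topples finitely often. Campailla, Forien and Taggi [4] proved that $\rho_c>0$ for all $d\ge1$. The next theorem shows that both phases are present in (1.1). It also shows that $A$ describes all active ergodic steady states, and not only the most active ones.

THEOREM 2.2. (a) *We have $\rho_c\le\rho_*\le1$, and $A(\rho)\ge(\rho-1)/(\rho+1)$ for $\rho>1$.*

(b) *Every $(r,\alpha)\in\Gamma$ with $\alpha>0$ satisfies $A(r-)\le\alpha\le A(r)$.*

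**3. The odometer.** We use the site-wise construction of [14]. Each site $x$ carries a rate one Poisson clock and a stack of instructions $I_{x,1},I_{x,2},\dots$, which are uniform among the neighbors of $x$. All these variables are independent. For $s:\mathbb Z^d\to\mathbb N_0$, let

$$\eta^s(x)=\eta(x)-s(x)+\sum_{x'\sim x}\#\{j\le s(x'):I_{x',j}=x\}.$$

This is the configuration obtained when each site $x$ emits $s(x)$ particles. Negative heights are allowed. Note that $\eta^s(x)$ is nondecreasing in $s(x')$ for $x'\ne x$.

The *sandpile in* $\Lambda\subset\mathbb Z^d$ *from* $\eta$ is $\eta_t=\eta^{u_t}$, where the odometer $u_t$ starts from zero and evolves as follows. When the clock of $x\in\Lambda$ rings and the height at $x$ is at least two, $u(x)$ increases by two. For $\Lambda=\mathbb Z^d$ this is the process of Section 2. We write $\partial\Lambda$ for the outer boundary of $\Lambda$ and $\bar\Lambda=\Lambda\cup\partial\Lambda$.

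LEMMA 3.1. *Let $u$ be the odometer of the sandpile from $\eta$ in a set containing the finite set $\Lambda$. Suppose that $u_{t_0}\ge s$, where $s$ is even on $\Lambda$. Let $w$ be the odometer of the sandpile in $\Lambda$ from some $\xi\le\eta^s$, built with the instructions beyond $s$ and the clocks after $t_0$. Then $u_{t_0+t}\ge s+w_t$ for all $t\ge0$.*

PROOF. Both sides are even on $\Lambda$. A ring at $x\in\Lambda$ can therefore destroy the inequality only if $u(x)=s(x)+w(x)$ and $x$ topples in the second system. But then $\eta^u(x)\ge\eta^{s+w}(x)\ge2$, so $x$ also topples in the first. □

In particular, the odometer is monotone in the domain and in the initial configuration. We rescale it by

(3.1) $$U^N(t,y)=\frac{u_{dN^2t}(\lfloor Ny\rfloor)}{2dN^2}.$$

*Barriers.* Let $\Psi$ be smooth on $[0,T]\times\mathbb R^d$, with bounded derivatives and $\Psi(0,\cdot)=0$. We call $\Psi$ an upper barrier if, for some $\delta>0$,

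(3.2) $$\partial_t\Psi\ge A(\rho_0+\Delta\Psi+4\delta)+2\delta.$$

We call it a lower barrier if, for some $\delta>0$,

(3.3) $$\partial_t\Psi<A(\rho_0+\Delta\Psi-\delta),\qquad\limsup_{|y|\to\infty}\ \sup_t\Psi(t,y)\le0.$$

The next lemma is a form of the classical stability of (1.1) under changes of the nonlinearity [2]. Its proof uses $\rho_*>0$, which is established independently after Lemma 5.5.

LEMMA 3.2. *Equation* (1.1) *has a unique weak solution. There are upper barriers $\Psi^+_\varepsilon$ and lower barriers $\Psi^-_\varepsilon$ such that, for every $t$, $\Psi^\pm_\varepsilon(t,\cdot)\to U(t,\cdot)$ weakly in $L^2_{\rm loc}$ as $\varepsilon\to0$.*

PROOF. Let $(\rho,a)$ and $(\rho',a')$ be pairs in $L^\infty([0,T];L^1\cap L^\infty)$ satisfying (2.2) with data $\rho_0$ and $\rho_0'$. Multiplying the difference of the equations by $a-a'$ gives

(3.4) $$\frac12\|\nabla(U-U')(t)\|_2^2+\int_0^t\!\!\int(a-a')(\rho-\rho')=\int(\rho_0-\rho_0')(U-U')(t).$$

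Uniqueness follows because the graph is monotone.

Let $b=\sup\rho_0$. Mollify $A$ to obtain a smooth nondecreasing function $A_\varepsilon$ with $A(\rho-\varepsilon)\le A_\varepsilon(\rho)\le A(\rho+\varepsilon)$, and put

$$A^+_\varepsilon(\rho)=A_\varepsilon(\rho+6\varepsilon)+\varepsilon(\rho+2),\qquad A^-_\varepsilon(\rho)=A_\varepsilon(\rho-3\varepsilon)+\varepsilon(\rho-b-1).$$

Choose smooth initial data with values in $[0,b]$, supported in a fixed ball and uniformly within $\varepsilon$ of $\rho_0$. The equation $\partial_t\rho_\varepsilon=\Delta A^\pm_\varepsilon(\rho_\varepsilon)$ is uniformly parabolic. By classical theory ([10], Chapter V), it has a smooth solution with values in $[0,b]$, bounded derivatives and conserved mass, which tends to zero at infinity uniformly on $[0,T]$.

Set $\Psi^\pm_\varepsilon=\int_0^tA^\pm_\varepsilon(\rho_\varepsilon)\,ds$. Then $|\rho_0+\Delta\Psi^\pm_\varepsilon-\rho_\varepsilon|\le\varepsilon$. Hence $\Psi^+_\varepsilon$ satisfies (3.2) and $\Psi^-_\varepsilon$ satisfies (3.3), with $\delta=\varepsilon$.

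Put $a_\varepsilon=A^\pm_\varepsilon(\rho_\varepsilon)-A^\pm_\varepsilon(0)$ and $U_\varepsilon=\int_0^ta_\varepsilon$. Since $\rho_*>0$, for small $\varepsilon$ we have $A_\varepsilon^\pm(0)=O(\varepsilon)$ and $0\le a_\varepsilon\le C\rho_\varepsilon$. Moreover, $(\rho_\varepsilon,a_\varepsilon)$ is within $C\varepsilon$ of the graph. Any two points within $C\varepsilon$ of a monotone graph satisfy

(3.5) $$(a-a')(\rho-\rho')\ge-2C\varepsilon\,(|a-a'|+|\rho-\rho'|).$$

By (3.4), $\nabla U_\varepsilon(t)$ is therefore Cauchy in $L^2$.

Let $(\rho,a)$ be a weak limit point of $(\rho_\varepsilon,a_\varepsilon)$. It satisfies (2.2), and (3.4) with the second pair equal to zero shows that $\iint a_\varepsilon\rho_\varepsilon\to\iint a\rho$. We conclude by Minty's argument. Let $(\rho',a')$ be the point of the graph with $\rho'+a'=\rho+a$. Apply (3.5) to this pair and $(\rho_\varepsilon,a_\varepsilon)$, integrate, and pass to the limit:

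$$0\le\iint(a-a')(\rho-\rho')=-\iint(\rho-\rho')^2.$$

Thus $(\rho,a)$ is a weak solution. By uniqueness, the whole family converges. □

THEOREM 3.3. *In the setting of Theorem* 2.1, *$\int U^N(t,y)H(y)\,dy$ converges in probability to $\int U(t,y)H(y)\,dy$, where $U$ is given by* (2.2).

**4. Proof of Theorems 2.1 and 3.3.** We begin by recovering the density from the odometer.

PROOF OF THEOREM 2.1. The total mass is conserved and has bounded mean, so we may take $H$ smooth. Put $H_N=H(\cdot/N)$. The process

$$\langle\pi^N_t,H\rangle-\langle\pi^N_0,H\rangle-N^{-d}\sum_xu_{dN^2t}(x)\,LH_N(x)$$

is a martingale with variance $O(N^{-d})$. Also, $2dN^2LH_N(x)=\Delta H(x/N)+o(1)$ uniformly. By Theorem 3.3, $\langle\pi_t^N,H\rangle$ converges in probability to $\int(\rho_0H+U\Delta H)$, which equals $\int\rho H$ by (2.2). □

We write w.h.p. for "with probability tending to one as $N\to\infty$."

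PROPOSITION 4.1. *Let $\Psi$ be an upper barrier, $t\le T$ and $\varepsilon>0$, and let $H\ge0$ be continuous with compact support. Then $\int U^N(t,\cdot)H\le\int\Psi(t,\cdot)H+\varepsilon$ w.h.p.*

PROPOSITION 4.2. *Let $\Psi$ be a lower barrier and $\varepsilon>0$. Then $U^N\ge\Psi-\varepsilon$ on $[0,T]\times\mathbb R^d$ w.h.p.*

PROOF OF THEOREM 3.3. For $H\ge0$, apply the two propositions to the barriers of Lemma 3.2. The general case follows by linearity. □

Proposition 4.2 is proved in Section 5.

PROOF OF PROPOSITION 4.1. We use microscopic time, up to $T_N=dN^2T$. Put $\rho_0^N=\rho_0(\cdot/N)$.

*Step 1: removing the noise.* Write $\eta_t=\eta_0+2\int_0^tLg_s\,ds+M_t$, where $M$ is a martingale, and define

$$Z_t=P_t(\eta_0-\rho_0^N)+\int_0^tP_{t-s}\,dM_s,\qquad V_t=\int_0^t(2g_s-Z_s)\,ds.$$

Since $dZ=LZ\,dt+dM$, we have $LV_t=\eta_t-Z_t-\rho_0^N$. For $t<0$, set $g=Z=V=0$ and $\eta=\rho_0^N$. A bar denotes the average over the space–time box $(x+\{1,\dots,\ell\}^d)\times[t-\ell,t]$.

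Let $q$ be the uniform probability on a cube of side $\ell$. A toppling at time $t-s$ changes $q*Z_t$ by a vector of squared $\ell^2$ norm at most $C\langle P_sq,-LP_sq\rangle$. The integral of this bound over $s\ge0$ is $C\ell^{-d}/2$. The total toppling rate is at most the number of particles, and the initial term contributes at most $\ell^{-d}\sum_x\rho_0^N(x)$. Hence

(4.1) $$\mathbb E\sum_x\bar Z_t(x)^2\le C\ell^{-d}N^d.$$

*Step 2: a one-block estimate.* Take $\delta$ from (3.2). Let $\mathcal B$ be the set of $(t,x)\in[0,T_N]\times\mathbb Z^d$ at which $\bar g>A(\bar\eta+\delta)+\delta$. We claim that every sequence of values of $N$ has a subsequence along which

(4.2) $$\lim_{\ell\to\infty}\limsup_{N\to\infty}N^{-d-2}\,\mathbb E|\mathcal B|=0.$$

The drift of $\sum_x|x|^2\eta_t(x)$ is at most the number of particles, and $\bar g>\delta$ on $\mathcal B$. The region $|x|>KN$ therefore contributes at most $C/(\delta K^2)$ to (4.2).

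Average the law of $\eta_t(x+\cdot)$ over $|x|\le KN$ and $t\le T_N$. These averages have bounded first moments. Along a subsequence they converge, for every integer $K$, to a steady state $\nu_K$. By the Feller property, the upper limit of the contribution of $|x|\le KN$ is at most $C(K)$ times the probability, for the process started from $\nu_K$, of the closed event

$$\bar g\ge A((\bar\eta+\delta)-)+\delta.$$

As $\ell\to\infty$, the pair $(\bar\eta,\bar g)$ converges in probability to a random point $(r,\alpha)$ of $\Gamma$. Since $\alpha\le A(r)$, the probability of this event tends to zero. This proves (4.2).

*Step 3: the running maximum.* Let

$$f_t(x)=\bar V_t(x)-2dN^2\,\Psi\left(\frac t{dN^2},\frac xN\right),\qquad F_t(x)=\max_{0\le s\le t}f_s(x).$$

Then $F_0=0$ and $0\le\partial_tF\le2\bar g+|\bar Z|$. Thus $F$ is square summable, and

(4.3) $$\int_0^{T_N}\sum_x\partial_tF\,LF\,dt=\frac12\langle F_{T_N},LF_{T_N}\rangle\le0.$$

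At almost every point where $\partial_tF>0$, we have $F=f$, and hence

$$\partial_tF=2\bar g-\bar Z-2\partial_t\Psi,\qquad LF\ge Lf=\bar\eta-\bar Z-\rho_0-\Delta\Psi+o(1).$$

Suppose that such a point is outside $\mathcal B$ and has $|\bar Z|\le\delta$. The first relation and (3.2) give $A(\bar\eta+\delta)>A(\rho_0+\Delta\Psi+4\delta)$. So $\bar\eta>\rho_0+\Delta\Psi+3\delta$, and $LF\ge\delta$ for large $N$. At all other points, $\partial_tF\,(\delta-LF)\le C(1+\bar Z^2)$ because $\bar\eta\ge0$. By (4.3),

$$\delta\sum_xF_{T_N}(x)\le\int_0^{T_N}\sum_x\partial_tF\,(\delta-LF)\,dt\le C|\mathcal B|+C(\delta)\int_0^{T_N}\sum_x\bar Z^2\,dt.$$

By (4.1) and (4.2), $N^{-d-2}\,\mathbb E\sum_xF_{T_N}(x)$ vanishes as $N\to\infty$ and then $\ell\to\infty$.

Finally, $u_t-2\int_0^tg_s\,ds$ is a martingale with variance $O(N^2)$ at each site. By (4.1) and the uniform continuity of $H$,

$$N^{-d-2}\,\mathbb E\left|\sum_xH(x/N)\{u_t(x)-\bar V_t(x)\}\right|\le C\ell^{-d/2}+o(1).$$

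Since $f_t\le F_{T_N}$, the proposition follows. □

**5. The lower bound.** We need a local setting. Let $O\subset\mathbb R^d$ be open and let $\rho_0:O\to[0,\infty)$ be continuous. For $B\subset\mathbb R^d$, write $B_N=NB\cap\mathbb Z^d$. For each $N$, consider the sandpile in a set containing $O_N$ from a random configuration $\eta\ge0$, and define $U^N$ by (3.1). We make two assumptions.

(H1) The stacks and clocks in $O_N$ have their usual law. They are independent of $\eta$ and of the other stacks and clocks.

(H2) For every compact $B\subset O$ and $\delta>0$, w.h.p. there is a function $e$ with $|e|\le\delta N^2$ such that $\eta(x)\ge\rho_0(x/N)-\delta+Le(x)$ on $B_N$.

To verify (H2), we use the identity

(5.1) $$\eta^\circ=P_n\eta^\circ+Le,\qquad e=-\int_0^nP_t\eta^\circ\,dt,$$

for a suitable $\eta^\circ\le\eta$. Suppose that $\eta^\circ$ has independent Poisson heights of means $\rho_0(x/N)$ over a compact neighborhood of $B$, and vanishes elsewhere. Then w.h.p. $\eta^\circ\le\log N$ everywhere and $P_N\eta^\circ\ge\rho_0-\delta$ on $B_N$. So (H2) holds with $n=N$.

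The next two lemmas are proved by coupling in Section 6. For $0<z<1$, put $r_z=(1+z)/(1-z)$.

LEMMA 5.1. *Let $Q\subset O$ be a closed cube, $Q'$ a compact subset of its interior, $\varphi$ a continuous function, $t\ge0$ and $\varepsilon>0$. There is $\beta>0$ such that the following holds w.h.p. If $U^N(t,\cdot)\ge\varphi$ on $Q$ outside a set of measure $\beta$, then $U^N(t,\cdot)\ge\varphi-\varepsilon$ on $Q'$.*

LEMMA 5.2. *Write $Q(R)=y_0+[-R,R]^d$, and suppose that $Q(3R)\subset O$. Let $\varphi$ be smooth, with $\rho_0+\Delta\varphi\ge r+3\delta$ on $Q(3R)$. Assume either that*

(a) *$(r,\alpha)=(r_z,z)$ for some $z$, or that*

(b) *$(r,\alpha)\in\Gamma$ and $\varphi>0$ on $Q(3R)$.*

*Let $t\ge0$, $0<h\le\delta R^2/(3d)$ and $\varepsilon>0$. Then w.h.p.*

$$U^N(t,\cdot)\ge\varphi+\varepsilon\ \text{ on }Q(3R)\quad\Longrightarrow\quad U^N(t+h,\cdot)\ge\varphi+\alpha h-\varepsilon\ \text{ on }Q(R/2).$$

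We also use a Poisson estimate. Fix $K$ and a compact $B\subset O$. With probability $1-O(N^{-p})$ for every $p$,

(5.2) each clock in $B_N$ rings at most $|J|+N^{1.1}$ times in each interval $J\subset[0,KN^2]$.

*Lower limits.* Consider the events (5.2) and those of Lemma 5.2 with rational parameters. Restrict $\varphi$ to polynomials with rational coefficients, and $(r,\alpha)$ to a countable dense subset of $\Gamma$ together with the pair $(3,1/2)$. This is a countable family. Realize all the systems on one probability space. Every sequence of values of $N$ has a subsequence along which, almost surely, each of these events holds for all large $N$.

For such a sample point, and along any further subsequence, we call

$$W(t,y)=\liminf_{N\to\infty,\ y'\to y}U^N(t,y')$$

a lower limit. It is nonnegative and lower semicontinuous, and it is nondecreasing and 1-Lipschitz in $t$. If the probabilities of some events $E_N$ do not tend to zero, Fatou's lemma provides a lower limit taken along values of $N$ for which $E_N$ occurs.

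A smooth function $\chi$ *touches* $W$ at $(t_0,y_0)\in(0,\infty)\times O$ if $\chi=W$ at this point and $\chi\le W$ at all nearby points with $t\le t_0$.

LEMMA 5.3. *Suppose that $\chi$ touches a lower limit $W$, and let $(r,\alpha)\in\Gamma$. At the touching point, $\partial_t\chi\ge0$ and:*

(i) *if $W>0$ and $\rho_0+\Delta\chi>r$, then $\partial_t\chi\ge\alpha$;*

(ii) *if $W=0$, then $\nabla\chi=0$;*

(iii) *if $W=0$, $\Delta\chi>0$ and $\rho_0+\Delta\chi>r$, then $\partial_t\chi\ge\alpha$.*

PROOF. We have $\partial_t\chi\ge0$ because $W$ is nondecreasing in time.

For (i), we may assume that $(r,\alpha)$ belongs to the dense subset. Fix a small cube around $y_0$ and then a small $h>0$. Take a polynomial $\varphi$ close in $C^2$ to $\chi(t_0-h,\cdot)-3\varepsilon$, and rational times close to $t_0-h$ and $t_0$. By compactness, the premise of Lemma 5.2(b) holds for large $N$. Letting $\varepsilon\to0$ in its conclusion gives

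$$\chi(t_0,y_0)=W(t_0,y_0)\ge\chi(t_0-h,y_0)+\alpha h,$$

which proves (i). The same argument with Lemma 5.2(a) shows that, whatever the value of $W$,

(5.3) $$\Delta\chi>3\quad\Longrightarrow\quad\partial_t\chi\ge1/2.$$

For (ii), let $0<\kappa<1$ and $K>0$. Near the touching point, $\kappa\chi+K\chi^2\le\max\{\chi,0\}\le W$. At that point this function has time derivative $\kappa\,\partial_t\chi$ and Laplacian $\kappa\Delta\chi+2K|\nabla\chi|^2$. If $\nabla\chi\ne0$, a small $\kappa$ and a large $K$ contradict (5.3).

For (iii), take $y_0=0$ and suppose that $\partial_t\chi<q<\alpha$. Choose an invertible symmetric matrix $M$, strictly smaller than the Hessian of $\chi$, with $\operatorname{tr}M>0$ and $\rho_0(0)+\operatorname{tr}M>r$. By (ii), the function

$$\chi_0=q(t-t_0)+\tfrac12\,y\cdot My$$

is strictly below $W$ on a small closed cylinder with top at time $t_0$, except at $(t_0,0)$. We may assume that $\rho_0+\operatorname{tr}M>r$ on this cylinder.

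Let $p$ be a unit eigenvector of $M$ with eigenvalue $\lambda>0$. For small $\varepsilon$, the minimum of $W-\chi_0-\varepsilon p\cdot y$ is nonpositive and is attained at a point $(t_1,y_1)$ off the bottom and the side of the cylinder. By (i), $W(t_1,y_1)=0$. By (ii), $y_1=-\varepsilon p/\lambda$. The minimum then equals $q(t_0-t_1)+\varepsilon^2/(2\lambda)>0$, a contradiction. □

Next we show that activity spreads instantly through a supercritical region.

LEMMA 5.4. *Let $O'\subset O$ be open and connected, with $\rho_0\ge\rho>\rho_*$ on $O'$. If $W(t_1,y_1)>0$ for some $y_1\in O'$, then $W>0$ on $(t_1,\infty)\times O'$. If also $t_1<1/2$, then $W(1,y)\ge\kappa R^2/2$ whenever $O'$ contains the closed ball of radius $R\le1$ around $y$. Here $\kappa\in(0,1)$ depends only on $\rho$ and $d$.*

PROOF. Choose $(r,\alpha)\in\Gamma$ with $r<\rho$ and $\alpha>0$. Suppose that $W(t_2,y_2)=0$ with $t_2>t_1$ and $y_2\in O'$. Join $y_1$ to $y_2$ by a smooth path $\gamma:[t_1,t_2]\to O'$. Take $R$ so small that the closed balls $B(\gamma(t),R)$ lie in $O'$ and $W(t_1,\cdot)>0$ on the first of them.

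Let $t_3>t_1$ be the first time at which $W(t,\cdot)$ has a zero in $B(\gamma(t),R/2)$. Zeros persist backward in time, so $W(t,\gamma(t))>0$ for $t\le t_3$. On the tube formed by the balls $B(\gamma(t),R)$, $t_1\le t\le t_3$, consider

$$\chi=\varepsilon(R^2-|y-\gamma(t)|^2).$$

For small $\varepsilon$ we have $\partial_t\chi<\alpha$ and $\rho+\Delta\chi>r$, and $W\ge\chi$ on the bottom and the side. Thus $W-\chi$ has a negative minimum at which $\chi$, minus a constant, touches $W$. By Lemma 5.3(i), $W=0$ there. By (ii), this point lies on the path, a contradiction.

For the last assertion, take $\kappa<\min\{\alpha,(\rho-r)/d\}$. On $[1/2,1]\times B(y,R)$, Lemma 5.3(i) excludes a negative minimum of $W-\kappa(t-1/2)(R^2-|\cdot-y|^2)$. □

It remains to show that macroscopic activity starts at all. Let $D=x+[0,\ell)^d$ be a lattice cube of side $\ell=4^j$. Its two *children* are the cubes of side $\ell/4$ with corners $x$ and $x+(\ell/4)e_1$. Its *target* is $x+[5\ell/8,7\ell/8]^d$. We say that $D$ *ignites* if the sandpile in $D$ satisfies $u_{d\ell^2}\ge\theta\ell^2$ on the target.

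LEMMA 5.5. *Let the heights be i.i.d. Poisson of mean $\rho>\rho_*$, and let $\theta=\kappa/200$, with $\kappa$ from Lemma* 5.4. *For all large $j$, a cube of side $4^j$ ignites with probability at least $1/2$.*

PROOF. Let $D'$ be a child of $D$. Let $E$ be either an event of positive probability determined by the heights, stacks and clocks in the children of $D'$, or the event that all heights in $D'$ exceed a given number. We claim that, uniformly in $E$,

(5.4) $$\lim_{j\to\infty}\mathbb P[D'\text{ ignites and }D\text{ does not}\mid E]=0.$$

Take $x=0$ and $N=\ell$. Let $O$ be the part of $(0,1)^d$ on which the first coordinate exceeds $1/8$ if $D'$ is the first child, and $3/8$ if it is the second. Then $O_N$ avoids the children of $D'$ and contains the targets of $D'$ and $D$. The conditional laws satisfy (H1) and (H2) with $\rho_0=\rho$.

If (5.4) failed, Lemma 3.1 would give a lower limit such that $W(1/16,\cdot)$ is positive somewhere in $O$, while $W(1,y)\le\theta/(2d)$ for some $y\in[5/8,7/8]^d$. This contradicts Lemma 5.4 with $R=1/10$.

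Fix $j_0$ so that the probability in (5.4) is at most $1/128$ for $j>j_0$. Call a cube of side $\ell_0=4^{j_0}$ *full* if all its heights exceed $\ell_0^2+2$. Each site of a full cube topples at every ring until it has emitted $\ell_0^2$ particles. Increasing $j_0$, we may thus assume that a full cube ignites with probability at least $1/2$.

A cube of side $\ell_0$ is *good* if it is full and ignites. A larger cube is good if it ignites and has a good child. Let $q_j$ be the probability that a cube of side $4^j$ is good, and put $q_{j_0-1}=q_{j_0}>0$.

The two children are good independently. Apply (5.4) to each child, with $E$ the event that it has a good child, or that it is full when its side is $\ell_0$. For a child of side $4^j$, this event has probability at most $2q_{j-1}$. Therefore

$$q_{j+1}\ge2q_j-q_j^2-q_{j-1}/32,\qquad j\ge j_0.$$

If $q_{j-1}\le4q_j$, this gives $q_{j+1}\ge q_j(15/8-q_j)\ge\min\{11q_j/8,1/2\}$, and in particular $q_j\le4q_{j+1}$. By induction, $q_j\ge1/2$ for all large $j$. □

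By Lemma 3.1 and translation invariance, for $\rho>\rho_*$ the origin topples infinitely often with probability at least $1/2$. Hence $\rho_*\ge\rho_c>0$.

PROOF OF PROPOSITION 4.2. Take $O=\mathbb R^d$ and $\delta$ from (3.3). Choose $t_1>0$ such that $\Psi<\varepsilon/2$ for $t\le t_1$. Cover the compact set $\{\rho_0\ge\rho_*+\delta\}$ by finitely many open balls on which $\rho_0\ge\rho_*+\delta/2$.

Given $k$, choose $c\le\sqrt{t_1}$ so small that each ball, dilated by $N$, contains $k$ disjoint cubes of side $4^j\in[cN/4,cN]$. By Lemmas 3.1 and 5.5, with probability at least $1-2^{-k}$ a given ball contains a cube of side $c/17$ on which $U^N(t_1,\cdot)\ge\theta c^2/(32d)$.

Suppose that the proposition fails. Take $k$ large and pass to values of $N$ along which these cubes converge. We obtain a lower limit $W$ such that $W(t_1,\cdot)$ is positive somewhere in each ball and $\min(W-\Psi)\le-\varepsilon$. Here we used that the set $\{\Psi\ge\varepsilon\}$ is compact. By Lemma 5.4, $W>0$ wherever $t>t_1$ and $\rho_0\ge\rho_*+\delta$.

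The minimum is attained at a time greater than $t_1$, and there $\Psi$, minus a constant, touches $W$. By Lemma 5.3 and (3.3), there is $(r,\alpha)\in\Gamma$ such that, at this point,

$$0\le\partial_t\Psi<\alpha,\qquad\rho_*\le r\le\rho_0+\Delta\Psi-\delta.$$

If $W>0$ there, this contradicts Lemma 5.3(i). If $W=0$, then $\rho_0<\rho_*+\delta$. Hence $\Delta\Psi>0$, which contradicts (iii). □

PROOF OF THEOREM 2.2. (a) We have seen that $\rho_c\le\rho_*$. Let $\rho>r_z$, and take a profile $\rho_0\le\rho$ equal to $\rho$ on a cube. Lemma 5.2(a), with $t=0$ and $\varphi=-\varepsilon$, gives $U^N(h,\cdot)\ge zh-2\varepsilon$ on a smaller cube w.h.p., where $h$ does not depend on $\varepsilon$. On the other hand, $(A(\rho+4\delta)+2\delta)t$ is an upper barrier for every $\delta>0$. Proposition 4.1 gives $A(\rho+)\ge z$ for all $\rho>r_z$. This proves the lower bound on $A$, and with it $\rho_*\le1$.

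(b) Start the sandpile from an ergodic steady state with parameters $(r,\alpha)$, where $\alpha>0$. We check (H2) with $\rho_0\equiv r$. In (5.1), take $\eta^\circ=\min\{\eta,K\}$ and $n=\delta N^2/K$. The function $P_n\eta^\circ$ is $O(1/N)$-Lipschitz. By the ergodic theorem it converges in probability, uniformly on $B_N$, to the spatial density of $\eta^\circ$. This density increases almost surely to $r$ as $K\to\infty$, so (H2) holds.

By (6.3) below, $U^N(t,y)\to\alpha t$ in probability, with error probabilities independent of $y$. Lemma 5.1 then gives $U^N(1,\cdot)\ge\alpha-\varepsilon$ on the unit cube w.h.p. Let $(r',\alpha')\in\Gamma$ with $r'<r$. Lemma 5.2(b) with $\varphi=\alpha-2\varepsilon$ yields $\alpha(1+h)\ge\alpha+\alpha'h-3\varepsilon$, with $h$ independent of $\varepsilon$. Hence $\alpha\ge\alpha'$, and so $\alpha\ge A(r-)$. The bound $\alpha\le A(r)$ holds by definition. □

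**6. Coupling.** In this section $K$ is fixed and $\Lambda$ is a subset of a lattice cube of side $KN$. We write w.o.p. (with overwhelming probability) if the probability of failure is $O(N^{-p})$ for every $p$. Let $G_\Lambda$ be the inverse of $-L$ with zero values outside $\Lambda$. It satisfies $G_\Lambda(x,x)\le CN$ and $\sum_{x'}G_\Lambda(x,x')\le CN^2$.

An *exploration* reads the instructions in $\bar\Lambda$ one at a time, in order within each stack. Its decisions may depend on the instructions already read and on independent randomness. When it stops, the unread instructions have their original law and are independent of the past. By (H1), the sandpile run up to a fixed time is an exploration whenever $\bar\Lambda\subset O_N$.

LEMMA 6.1. *Suppose that an exploration reads $s(x)$ instructions at $x$. There is a function $\Xi$, vanishing outside $\Lambda$, such that*

$$\eta^s-\eta=L(s+\Xi)\quad\text{on }\Lambda.$$

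*W.o.p., either $\max_{\bar\Lambda}s>3KN^2$ or $\max|\Xi|\le N^{1.6}$.*

PROOF. The identity holds with

$$\Xi(x)=-\sum_{x'\in\bar\Lambda}\ \sum_{j\le s(x')}\{G_\Lambda(x,I_{x',j})-\mathbb E\,G_\Lambda(x,I_{x',j})\}.$$

The terms belonging to $x'$ are centered and bounded by $b_{x'}=2\max_{x''\sim x'}|G_\Lambda(x,x'')-G_\Lambda(x,x')|$. Summation by parts gives $\sum_{x'}b_{x'}^2\le CG_\Lambda(x,x)\le CN$. By Hoeffding's lemma and optional stopping, for every real $\lambda$,

$$\mathbb E\exp\Big\{\lambda\Xi(x)-\frac{\lambda^2}2\sum_{x'}s(x')b_{x'}^2\Big\}\le1.$$

The probability that $\max s\le3KN^2$ and $|\Xi(x)|>N^{1.6}$ is thus at most $2\exp\{-cN^{0.2}\}$. □

The next lemma says that the heights reveal almost nothing about the parity of the odometer. Given $\pi\in\{0,1\}^\Lambda$, a *layer of parity* $\pi$ is a family of independent variables $m(x)$, $x\in\bar\Lambda$, independent of the stacks. Each is Poisson of mean $N$, conditioned for $x\in\Lambda$ on $m(x)\equiv\pi(x)\pmod2$. Its *effect* $X$ is the restriction of $\eta^m-\eta$ to $\Lambda$.

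LEMMA 6.2. *The laws of $X$ for any two parities are at total variation distance $O(e^{-cN})$.*

PROOF. First omit the conditioning. The numbers $Y_{x,x'}$ of jumps along directed edges out of sites of $\bar\Lambda$ are then independent and Poisson of mean $\mu=N/(2d)$. For $x\in\Lambda$, put $Y_x=Y_{x,x+e_1}$ and $F_x=Y_x-Y_{x+e_1,x}$. Let $\mathcal F$ be generated by the net flows $F_x$ and by the numbers of jumps along all remaining edges. Then $X$ is $\mathcal F$-measurable.

Given $\mathcal F$, the $Y_x$ are independent. Proceeding along lines parallel to $e_1$, one sees that exactly one choice of their parities makes $m\equiv\pi$ on $\Lambda$. Hence

$$2^{|\Lambda|}\,\mathbb P[m\equiv\pi\mid\mathcal F]\ge\prod_x(1-\beta_x),\qquad\beta_x=\big|\mathbb E[(-1)^{Y_x}\mid F_x]\big|.$$

Also, $2^{|\Lambda|}\,\mathbb P[m\equiv\pi]\le(1+e^{-2N})^{|\Lambda|}$. Conditioning on $m\equiv\pi$ therefore changes the law on $\mathcal F$ by at most $\sum_x(\mathbb E\beta_x+e^{-2N})$ in total variation.

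Now $\mathbb E\beta_x=\sum_k|\mathbb E[(-1)^{Y_x};F_x=k]|$. The summands are the moduli of the Fourier coefficients of

$$\mathbb E[(-1)^{Y_x}e^{i\theta F_x}]=\exp\{-2\mu-2i\mu\sin\theta\},$$

so each is at most $e^{-2\mu}$. Thus $\mathbb E\beta_x\le(4N+1)e^{-2\mu}+\mathbb P[|F_x|>2N]=O(e^{-cN})$. □

We can now transfer the toppling speed of a stationary system to any configuration that has enough mass.

PROPOSITION 6.3. *Let $x_0\in\Lambda$, $\xi\in\mathbb Z^\Lambda$ and $N^{1.9}\le\tau\le KN^2$. Suppose that $v:\bar\Lambda\to[0,\infty)$ satisfies*

(6.1) $$v\ge3\tau\ \text{ on }\partial\Lambda,\qquad r+Lv\le\xi\ \text{ on }\Lambda\cap\{v<3\tau\}.$$

(a) *If $r=r_z$, then w.o.p. the odometer $w$ of the sandpile in $\Lambda$ from $\xi$ satisfies*

$$w_\tau(x_0)\ge2z\tau-v(x_0)-N^{1.8}.$$

(b) *Let $(r,\alpha)\in\Gamma$ and $\varepsilon>0$. Let $X$ be the effect of a layer of parity zero, built from independent stacks. Then w.h.p. the odometer $w$ of the sandpile in $\Lambda$ from $\xi+X$ satisfies*

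$$w_\tau(x_0)\ge2\alpha\tau-v(x_0)-\varepsilon N^2.$$

*Both estimates are uniform in $\Lambda$, $x_0$, $\xi$, $\tau$ and $v$.*

PROOF. *Step 1: the reference system.* We choose a stationary system $\zeta_t$ on $\mathbb Z^d$, with density $r'$ and odometer $u'$. Write $\zeta=\zeta_0$ and put

(6.2) $$v'=\int_0^NP_t\zeta\,dt+G_\Lambda|P_N\zeta-r'|.$$

Then $v'\ge0$, and $\zeta+Lv'\le r'$ on $\Lambda$.

In case (b), the reference is the sandpile in an ergodic steady state with parameters $(r,\alpha)$, so $r'=r$. The ergodic theorem gives $\mathbb E|P_N\zeta(0)-r|\to0$, and hence $\mathbb Ev'(x_0)=o(N^2)$.

By Birkhoff's theorem, $u'_t(x)/t$ has an almost sure limit in $[0,2]$. This limit is harmonic in $x$, because $\zeta_t-\zeta-Lu'_t$ is a martingale of variance $O(t)$ and $\zeta_t$ is stationary. Being bounded, it is constant in $x$, and so it is invariant under all shifts. Therefore

(6.3) $$u'_t(x)/t\to2\alpha\quad\text{almost surely.}$$

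In case (a), the reference has particles of two colors. At each ring the site emits one particle of each color present, in a fixed order, using the next instructions of its stack. Each color by itself is the symmetric zero-range process with unit rate. We start each color from the product measure with marginals $(1-z)z^k$, which is stationary ([9], Chapter 2). Thus $r'=2z/(1-z)=r-1$.

The kernel of $P_t$ has $\ell^2$ norm at most $Ct^{-1/4}$. Moment bounds for independent sums then give $\|v'(x_0)\|_p\le C_pN^{7/4}$ for every $p$.

Let $f$ be the odometer of one color at time $\tau$. Up to a martingale, it is the time integral of the indicator that this color is present. These indicators are i.i.d. with mean $z$ at each time, so $\|P_Nf(x_0)-z\tau\|_p\le C_pN^{7/4}$.

Moreover, $Lf$ is the change of height of this color, minus a martingale. Burkholder's inequality gives $\|P_tLf(x_0)\|_p\le C_p(1+Nt^{-1/4})$. Since $P_Nf-f=\int_0^NP_tLf\,dt$, we obtain $\|f(x_0)-z\tau\|_p\le C_pN^{7/4}$. Hence, w.o.p.,

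(6.4) $$v'(x_0)+|u'_\tau(x_0)-2z\tau|\le N^{1.77}.$$

*Step 2: forced moves.* Put $\xi'=\xi-1$ in case (a) and $\xi'=\xi$ in case (b). Let $n=\lfloor3\tau\rfloor$ and $V=v+v'$. Then $V\ge n$ on $\partial\Lambda$, and $\zeta+LV\le\xi'$ on $\Lambda\cap\{V<n\}$.

Explore the stacks of the reference as follows. Start with $s=n$ on $\partial\Lambda$ and $s=0$ on $\Lambda$. As long as some $x\in\Lambda$ has $s(x)<n$ and $\zeta^s(x)>\xi'(x)$, increase $s(x)$ by one. At the end, for $x\in\Lambda$,

(6.5) $$s(x)<n\ \Rightarrow\ \zeta^s(x)\le\xi'(x),\qquad s(x)>0\ \Rightarrow\ \zeta^s(x)\ge\xi'(x).$$

Take $\Xi$ from Lemma 6.1. We claim that, when $|\Xi|\le N^{1.6}$,

(6.6) $$s\le V+2N^{1.6}.$$

Otherwise the maximum of $s+\Xi-V$ exceeds $N^{1.6}$. At any maximizer $x$ we then have $n\ge s(x)>V(x)\ge0$. So $x\in\Lambda$, and by (6.5),

$$L(s+\Xi-V)(x)=\zeta^s(x)-\zeta(x)-LV(x)\ge0.$$

All neighbors of $x$ are thus maximizers too. This is impossible, since $\Lambda$ is finite.

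*Step 3: comparison.* In case (a), put $m=0$ and $X'=0$. In case (b), let $m$ be a layer of parity $s\bmod2$, applied to the instructions beyond $s$, and let $X'$ be its effect. Put $\sigma=s+m$. In case (b), $\sigma$ is even on $\Lambda$.

Let $w$ be the odometer of the sandpile in $\Lambda$ from $\xi+X'$, built with the clocks of the reference and its instructions beyond $\sigma$. By Lemma 6.2, $w$ has the law in the statement, up to $O(e^{-cN})$ in total variation.

W.o.p. no clock in $\bar\Lambda$ rings more than $n/2$ times before time $\tau$. We claim that then

(6.7) $$u'_t\le\sigma+w_t\quad\text{on }\bar\Lambda,\qquad t\le\tau.$$

This is clear where $s=n$. Consider a ring at any other site $x$, and suppose that (6.7) holds just before it. Suppose that the reference emits $k\in\{1,2\}$ particles and that $u'(x)+k>\sigma(x)+w(x)$. We must show that $x$ also topples in the system with odometer $w$. We have

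$$\zeta^{\sigma+w}(x)\ge\zeta^{u'}(x)-(\sigma+w-u')(x)\ge k-(k-1)=1.$$

In case (b), $k=2$ and parity forces $u'(x)=\sigma(x)+w(x)$, so the last bound improves to $2$. By (6.5), $\zeta^\sigma(x)\le\xi'(x)+X'(x)$. In both cases, the height of $x$ in the system with odometer $w$ is therefore

$$(\xi+X'+\zeta^{\sigma+w}-\zeta^\sigma)(x)\ge\zeta^{\sigma+w}(x)+(\xi-\xi')(x)\ge2.$$

This proves (6.7). Together with (6.6), it gives

$$w_\tau(x_0)\ge u'_\tau(x_0)-v(x_0)-v'(x_0)-2N^{1.6}-m(x_0).$$

Since $m(x_0)\le2N$ w.o.p., Step 1 completes the proof. □

PROOF OF LEMMA 5.1. Take $K>dt$ larger than the side of $Q$, and use microscopic time. For $\gamma>0$, let $\tilde u_t$ solve

$$\tilde u_t-\gamma N^2L\tilde u_t=u_t\quad\text{in }Q_N,\qquad\tilde u_t=0\quad\text{outside }Q_N.$$

Thus $\tilde u_t(x)$ is the mean of $u_t$ at the position of a random walk from $x$, killed on leaving $Q_N$, at an independent exponential time of mean $\gamma N^2$. Let $F_t=\max_{Q_N}(\tilde u_t-u_t)$. We claim that for each $z$, w.o.p.,

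(6.8) $$\sup_{t\le KN^2}F_t\le\{r_z\gamma+3(1-z)K\}N^2.$$

Put $\tau=N^{1.9}$. By (5.2), $\tilde u$ increases by at most $2\tau+2N^{1.1}$ during a time $\tau$, and so does $F$. Let $t$ be a multiple of $\tau$, and suppose that $F_t\ge r_z\gamma N^2+3\tau$. With $\Xi$ from Lemma 6.1 for $s=u_t$, put

$$v=F_t-(\tilde u_t-u_t)+\Xi+N^{1.6}.$$

Then $v\ge0$, and $v\ge3\tau$ on $\partial Q_N$. Where $v<3\tau$ we have $\tilde u_t-u_t>r_z\gamma N^2$. At such sites $L\tilde u_t>r_z$, and

$$Lv=\eta_t-\eta-L\tilde u_t\le\eta_t-r_z.$$

Thus (6.1) holds with $\xi=\eta_t$. By the Markov property, Lemma 3.1 and Proposition 6.3(a), w.o.p.

$$u_{t+\tau}-u_t\ge2z\tau-v-N^{1.8}\quad\text{on }Q_N.$$

It follows that $F_{t+\tau}\le F_t+2(1-z)\tau+2N^{1.8}$. Since $F_0=0$ and there are at most $KN^{0.1}$ steps, (6.8) follows.

Choose $z$ close to one, and then $\gamma$ small, so that the factor in braces in (6.8) is less than $\varepsilon$. Decrease $\gamma$ so that, for large $N$, the random walk average of $\varphi$ is within $\varepsilon/4$ of $\varphi$ on $Q'$. With $\gamma$ now fixed, the bound $P_t(x,x')\le Ct^{-d/2}$ shows that the weight of any set of $2\beta N^d$ sites tends to zero with $\beta$, uniformly in $x$ and $N$. Since $u\ge0$, the lemma follows. □

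PROOF OF LEMMA 5.2. Let $\Lambda=Q(2R)_N$, $\tau=dN^2h$ and $\varphi_N=2dN^2\varphi(\cdot/N)$, so that $L\varphi_N=\Delta\varphi+o(1)$. Take $e$ from (H2) with a parameter $\delta'\le\min\{\delta,\varepsilon/10\}$. On $\bar\Lambda$ define

$$s=u_{dN^2t}\ \text{ in case (a)},\qquad s=2\lfloor\varphi_N/2\rfloor\ \text{ in case (b)}.$$

Let $\xi=\eta^s$, and take $\Xi$ from Lemma 6.1. For $x_0\in Q(R)_N$, put

$$v(x)=(s+\Xi-\varphi_N+e)(x)+2\delta'N^2+\delta|x-x_0|^2.$$

We have $s\ge\varphi_N-2$, by definition in case (b) and by the premise of the lemma in case (a). Hence $v\ge\delta|x-x_0|^2$, which is at least $3\tau$ on $\partial\Lambda$. Moreover,

$$Lv=\xi-\eta-L\varphi_N+Le+\delta\le\xi-\rho_0-\Delta\varphi+2\delta+o(1)\le\xi-r.$$

So (6.1) holds. Note also that $s(x_0)-v(x_0)\ge\varphi_N(x_0)-4\delta'N^2$.

In case (a), condition on the past at time $dN^2t$. Lemma 3.1, Proposition 6.3(a) and a union bound over $x_0$ give, w.h.p.,

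(6.9) $$u_{dN^2(t+h)}(x_0)\ge\varphi_N(x_0)+2\alpha\tau-5\delta'N^2$$

throughout $Q(R)_N$. This proves the assertion.

In case (b), let $m$ be an independent layer of parity zero. Let $w$ be the odometer of the sandpile in $\Lambda$ from $\eta^{s+m}$, built with the instructions beyond $s+m$ and the clocks after $dN^2t$. Since $s$ is deterministic, this definition does not involve the actual evolution. Conditionally on $\eta$ and the first $s$ instructions, Proposition 6.3(b) applies to $w$. The fraction of sites $x_0\in Q(R)_N$ at which $w_\tau(x_0)<2\alpha\tau-v(x_0)-\delta'N^2$ therefore tends to zero in probability.

W.o.p. $m\le2N$ on $\bar\Lambda$. The premise of the lemma then implies $u_{dN^2t}\ge s+m$ there. By Lemma 3.1, (6.9) holds outside a vanishing fraction of $Q(R)_N$. Lemma 5.1 extends the bound, with an arbitrarily small loss, to all of $Q(R/2)$. □

## REFERENCES

[1] BARLES, G. and PERTHAME, B. (1987). Discontinuous solutions of deterministic optimal stopping time problems. *RAIRO Modél. Math. Anal. Numér.* **21** 557–579.

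[2] BÉNILAN, P. and CRANDALL, M. G. (1981). The continuous dependence on $\varphi$ of solutions of $u_t-\Delta\varphi(u)=0$. *Indiana Univ. Math. J.* **30** 161–177.

[3] BLONDEL, O., ERIGNOUX, C. and SIMON, M. (2021). Stefan problem for a nonergodic facilitated exclusion process. *Probab. Math. Phys.* **2** 127–178.

[4] CAMPAILLA, C., FORIEN, N. and TAGGI, L. (2024). The critical density of the stochastic sandpile model. arXiv:2410.18905.

[5] CHATTERJEE, S., DAS, A. and PRADHAN, P. (2018). Hydrodynamics, density fluctuations and universality in conserved stochastic sandpiles. *Phys. Rev. E* **97** 062142. arXiv:1711.03793.

[6] DHAR, D. (1999). Some results and a conjecture for Manna's stochastic sandpile model. *Phys. A* **270** 69–81.

[7] GRAVNER, J. and QUASTEL, J. (2000). Internal DLA and the Stefan problem. *Ann. Probab.* **28** 1528–1562.

[8] HOFFMAN, C., HU, Y., RICHEY, J. and RIZZOLO, D. (2022). Active phase for the stochastic sandpile on $\mathbb Z$. arXiv:2212.08293.

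[9] KIPNIS, C. and LANDIM, C. (1999). *Scaling Limits of Interacting Particle Systems.* Springer, Berlin.

[10] LADYŽENSKAJA, O. A., SOLONNIKOV, V. A. and URAL'CEVA, N. N. (1968). *Linear and Quasi-linear Equations of Parabolic Type.* Amer. Math. Soc., Providence, RI.

[11] MANNA, S. S. (1991). Two-state model of self-organized criticality. *J. Phys. A* **24** L363–L369.

[12] PEGDEN, W. and SMART, C. K. (2013). Convergence of the Abelian sandpile. *Duke Math. J.* **162** 627–642.

[13] PODDER, M. and ROLLA, L. T. (2020). Uniform threshold for fixation of the stochastic sandpile model on the line. arXiv:2001.04268.

[14] ROLLA, L. T. and SIDORAVICIUS, V. (2012). Absorbing-state phase transition for driven-dissipative stochastic dynamics on $\mathbb Z$. *Invent. Math.* **188** 127–150.

[15] ROLLA, L. T., SIDORAVICIUS, V. and ZINDY, O. (2019). Universality and sharpness in activated random walks. *Ann. Henri Poincaré* **20** 1823–1835.

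[16] SIDORAVICIUS, V. and TEIXEIRA, A. (2017). Absorbing-state transition for stochastic sandpiles and activated random walks. *Electron. J. Probab.* **22** no. 33.

[17] TAPADER, D., PRADHAN, P. and DHAR, D. (2021). Density relaxation in conserved Manna sandpiles. *Phys. Rev. E* **103** 032122. arXiv:2011.01173.
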